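\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\sI}{\sqrt{-1}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\ru}{\mathrm{u}}
\newcommand{\rub}{\overline{\mathrm{u}}}
\newcommand{\rmm}{\mathrm{m}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
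\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Automorphic pairs of distributions in higher rank,\\ and converse theorems with poles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Knopp's ``Mittag--Leffler'' phenomenon does not occur in higher rank. For $n\geq 2$, every non-constant automorphic pair of distributions on $Sym(n,\bR)$ comes from an automorphic distribution for an arithmetic group, and its weight is rational. For a lattice with property (T), a vector which is invariant only up to solutions of differential equations gives rise to a true automorphic form. From the latter result we derive converse theorems for Siegel modular forms of every degree $n\geq 2$ and every level, and for $GL(n)$ with $n\geq 3$. They allow poles with unknown residues, and they use no ramified twists.
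\end{abstract}

\section{Introduction}

The goal of this paper is to find out how much a converse theorem must assume about poles when the group has rank at least two. In rank one some assumption is unavoidable. Knopp \cite{Kn} constructed Dirichlet series which satisfy Hecke's functional equation and have arbitrarily prescribed symmetric principal parts at finitely many points. Most of these series do not come from modular forms.

Miyazaki \cite{Mi} expressed this in the language of automorphic pairs, which were introduced by Suzuki \cite{Su} and generalized by Sato and Tamura \cite{ST}. An automorphic pair on $Sym(n,\bR)$ consists of two Fourier series $T_1,T_2$ which are exchanged by $x\mapsto -x^{-1}$ on the open set $\det x\neq 0$. Nothing is required along $\det x=0$. For $n=1$, it is proved in \cite{Mi} that such pairs correspond to Dirichlet series with functional equations, and that a pair comes from an automorphic distribution exactly when these series have no extra poles. As Sato observed, Knopp's series then give infinitely many independent pairs which do not come from automorphic distributions.

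We have three purposes. The first is to settle the same question for $n\geq 2$. In Theorem \ref{thm:pair} we start from arbitrary real lattices and an arbitrary complex weight. We show that every non-constant automorphic pair comes from an automorphic distribution for an arithmetic group, and that the weight is rational. Thus the extra pairs and the continuous families of weights are peculiar to $n=1$.

The second purpose is a converse theorem for Siegel modular forms. For cusp forms of level one, such a theorem is due to Imai \cite{Im} in degree two, and to unpublished work of Weissauer in general degree. Arakawa, Makino and Sato \cite{AMS} treated non-cuspidal forms of degree two. The difficulty in the non-cuspidal case is that the Koecher--Maass series do not contain the Fourier coefficients of singular index, which appear only through complicated poles. In Theorem \ref{thm:KM} the degree $n\geq 2$ is arbitrary, and the weight $k$ and the level $N$ are at first arbitrary real numbers. We assume only that the poles lie on an algebraic hypersurface in the space of spectral parameters. We prove that $N$ is rational and that $2k$ is an integer. If $k>n+1$, we prove that singular coefficients can be supplied so that the Fourier series becomes modular. No Dirichlet characters and no Euler products are used.

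The third purpose is a converse theorem with poles for $GL(n)$. For $GL(2)$ such theorems were given by Li \cite{Li} and by Booker and Krishnamurthy \cite{BK1}. For $n\geq 3$, the theorems of Cogdell and Piatetski-Shapiro \cite{CPS} require entire $L$-functions, and in applications poles are avoided by a highly ramified twist \cite{CPS2}. That device is not available in the version with unramified twists (\cite[Theorem 3]{CPS}, \cite{BK2}). In Theorem \ref{thm:GL} we use only unramified twists, over $\bQ$, and we allow any poles on an algebraic hypersurface. The hypothesis is satisfied by Eisenstein series as well as by cusp forms. We do not know whether it would suffice to assume finitely many poles for each twist, with no uniformity.

Let us explain the method for the last two results. The functional equations produce two vectors $f_1,f_2$, invariant under lattices in opposite unipotent groups. In the absence of poles $f_1=f_2$, and the two lattices generate an arithmetic group $\Gamma$. This way of avoiding ramified twists is known (\cite{CPS}, \cite{BK2}, \cite{Zh}, \cite{LZ}). In the presence of poles we only know that $f_1-f_2$ satisfies a differential equation. Then $\gamma f_1-f_1$ is a torsion vector over the enveloping algebra for every $\gamma\in\Gamma$. Our main new result, Theorem \ref{thm:main}, converts such a vector into an automorphic form. It is purely algebraic, and it applies to any Zariski dense group with property (T).

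To prove it, we let $\Gamma$ act on the components of characteristic varieties and remove them one dimension at a time. This induction is modelled on the regularization of birational actions by Cantat and Cornulier \cite{CC}, \cite{Co}. The last step uses a theorem of Losev \cite{Lo}.

\subsection*{Notation}
We put $e(z)=e^{2\pi\sI z}$. The Siegel upper half space of degree $n$ is $\gH_n$, and $\Hol(\gH_n)$ is the space of holomorphic functions on it. The cone of positive definite matrices in $Sym(n,\bR)$ is $\cP_n$. We write $U(\g)$ for an enveloping algebra, $Z(\g)$ for its center, and $u\mapsto\check u$ for the anti-automorphism which is $-1$ on $\g$. The adele ring of $\bQ$ is $\bA$.

\section{Main results}

This section contains the definitions and the statements. The proofs occupy \S\ref{sec:torsion}--\S\ref{sec:GL}.

\subsection{Automorphic pairs of distributions on $Sym(n,\bR)$}

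Let $n\geq 2$, $V=Sym(n,\bR)$ and $G=Sp(n,\bR)\subset SL(2n,\bR)$. The universal covering group $\widetilde G$ consists of pairs $(g,j)$, where $g=\left(\begin{smallmatrix}*&*\\ C&D\end{smallmatrix}\right)\in G$ and $j(Z)$ is a holomorphic logarithm of $\det(CZ+D)$ on $\gH_n$. For $x\in V$ and $a\in SL(n,\bR)$, put
\[
\ru(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\rub(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
\rmm(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The first three subgroups lift canonically to $\widetilde G$. Let $\tilde w$ be the lift of $w$ with $j(\sI\,1_n)=n\pi\sI/2$.

Let $X$ be the Lagrangian Grassmannian. For $\xi\in X$, let $U_\xi$ be the set of points transversal to $\xi$, and let $Z_\xi=X\smallsetminus U_\xi$. We identify $U_\infty$ with $V$. Then $Z_\xi\cap V$ is the zero set of a nonzero polynomial $\det(Cx+D)$. For $\mu,\nu\in\bC$, the formula
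\[
(T|(g,j))(x)=|\det(Cx+D)|^{2\nu-\frac{n+1}{2}}\,e^{-\sI\mu\,\mathrm{Im}\,j(x)}\,T(gx)
\]
defines a $\widetilde G$-equivariant line bundle on $X$. Its distribution sections form the space $I^{-\infty}_{\mu,\nu}$ of distribution vectors of a degenerate principal series.

A \emph{shifted lattice} $L$ is a translate of a lattice in $V$. We denote by $L^\vee$ the dual of that lattice for the form $\tr(xy)$. Let $\sgn(x)$ be the signature of $x$, and put
\[
J_{\mu,\nu}(x)=e^{-\pi\sI\mu\sgn(x)/2}\,|\det x|^{-2\nu-\frac{n+1}{2}}.
\]
An \emph{automorphic pair} for $(L_1,L_2)$ with the factor $J_{\mu,\nu}$ is a pair of distributions $T_i(x)=\sum_{l\in L_i}\alpha_i(l)e(\tr lx)$, with $\alpha_i$ of polynomial growth, such that
\begin{equation}\label{eq:pair}
T_1(f)=T_2\bigl(J_{\mu,\nu}(x)f(-x^{-1})\bigr)\qquad(f\in C_0^\infty(\{\det x\neq0\})).
\end{equation}
For $n=1$ this is the definition in \cite{Mi}.

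\begin{thm}\label{thm:pair}
Let $n\geq 2$, and let $(T_1,T_2)$ be an automorphic pair such that $T_1$ is not constant. Let $\Gamma\subset G$ be generated by $\ru(L_1^\vee)$ and $\rub(L_2^\vee)$.

\noindent(i) $\Gamma$ is an arithmetic lattice in $G$.

\noindent(ii) There is a unique $\lambda\in I^{-\infty}_{\mu,\nu}$ which is an eigenvector for the inverse image of $\Gamma$ in $\widetilde G$, and such that $\lambda$ and $\lambda|\tilde w^{-1}$ restrict on $V$ to $T_1$ and $e^{\pi\sI n\mu/2}T_2$.

\noindent(iii) $\mu\in\bQ$. If $L_1^\vee$ and $L_2^\vee$ consist of rational matrices, then $2\mu\in\bZ$.
\end{thm}

This theorem is proved in \S\ref{sec:pair}.

\subsection{Vectors which are invariant modulo torsion}\label{subsec:main}

Let $\g$ be a complex semisimple Lie algebra with adjoint group $\bG$. Let $A$ be a quotient of $U(\g)$ which is a domain and on which $Z(\g)$ acts by scalars. It has finite length as a bimodule (see \cite[Theorem 1.3]{Lo}), so it has a smallest nonzero two-sided ideal $I$, and $I^2=I$. Put $\tilde I=I\otimes_AI$, and denote the multiplication map $\tilde I\to I$ by $x\mapsto\bar x$. If $A$ is simple, then $\tilde I=A$.

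Let $\Gamma$ be a group with a homomorphism to $\bG$ whose image is Zariski dense. An \emph{$(A,\Gamma)$-module} is an $A$-module $M$ with an action of $\Gamma$ such that $\gamma(um)=\gamma(u)\,\gamma m$. The vectors killed by some nonzero element of $A$ form a submodule $M_\tor$.

The group $\Gamma$ has \emph{property} (FW) if the following holds. Whenever $S$ is a subset of a $\Gamma$-set with $S\triangle\gamma S$ finite for all $\gamma$, there is a $\Gamma$-stable subset $S'$ with $S\triangle S'$ finite. Property (T) implies (FW); see \cite[\S3]{Co}. In particular, lattices in simple Lie groups of real rank at least two have (FW).

\begin{thm}\label{thm:main}
Assume that $\Gamma$ has property {\rm(FW)}. Let $M$ be an $(A,\Gamma)$-module, and let $f\in M$ satisfy $\gamma f-f\in M_\tor$ for all $\gamma\in\Gamma$. Then there is a unique $A$-linear $\Gamma$-equivariant map $\varphi\colon\tilde I\to M$ such that
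\[
\varphi(x)-\bar xf\in M_\tor\qquad(x\in\tilde I).
\]
\end{thm}

When $A$ is simple, this says that $f$ is an invariant vector plus a torsion vector.

Now let $G_\bR$ be the group of real points of a connected reductive group, with maximal compact subgroup $K$. Let $\g$ be its complexified derived Lie algebra.

\begin{cor}\label{cor:main}
Let $V$ be an irreducible Casselman--Wallach representation of $G_\bR$, whose continuous dual $M$ is a module over an algebra $A$ as above. Let $\Gamma\subset G_\bR$ be a discrete subgroup with property {\rm(FW)} and with Zariski dense image in $\bG$. Suppose that $M/M_\tor$ has a nonzero $\Gamma$-invariant vector. Then the Harish-Chandra module $V_K$ is a quotient of a module of automorphic forms on $\Gamma\backslash G_\bR$.
\end{cor}

Both statements are proved in \S\ref{sec:torsion}.

\subsection{Koecher--Maass series}

Let $n\geq 2$, $k\in\bR$ and $N\in\bR_{>0}$. Let $a,b$ be $SL(n,\bZ)$-invariant functions on the positive definite half-integral matrices of size $n$, bounded by a power of the determinant. Put
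\begin{gather*}
F_1(Z)=\sum_{T>0}a(T)e(\tr TZ),\qquad F_2(Z)=\sum_{T>0}b(T)e(\tr TZ),\\
h^*(Z)=N^{-nk/2}\det(Z/\sI)^{-k}\,h(-(NZ)^{-1})\qquad(h\in\Hol(\gH_n)).
\end{gather*}
Let $\bD$ be the algebra of $GL(n,\bR)$-invariant differential operators on $\cP_n$. A \emph{Gr\"ossencharacter} is an eigenfunction $\phi$ of $\bD$ on $SL(n,\bZ)\backslash\cP_n$ which is homogeneous of degree $0$ and of moderate growth. Put $\hat\phi(Y)=\phi(Y^{-1})$. For $\mathrm{Re}(s)\gg0$, we define
\begin{align}
\Lambda(a,\phi,s)&=\int_{SL(n,\bZ)\backslash\cP_n}F_1(\sI Y/\sqrt N)\,\phi(Y)(\det Y)^s\,d^*Y\nonumber\\
&=c_n\Bigl(\frac{\sqrt N}{2\pi}\Bigr)^{ns}\prod_{j=1}^n\Gamma(s-\alpha_j)\sum_{T/SL(n,\bZ)}\frac{a(T)\hat\phi(T)}{\varepsilon(T)(\det T)^s}.\label{eq:KM}
\end{align}
Here $d^*Y$ is the invariant measure, $c_n$ is a positive constant, $\varepsilon(T)$ is the number of automorphs of $T$, and $\alpha_1,\dots,\alpha_n$ are the spectral parameters of $\phi$; see \cite{Ma}. The eigenvalues of $\bD$ on $\phi\cdot\det^s$ are given by the symmetric polynomials in $s-\alpha_1,\dots,s-\alpha_n$. We consider the following condition.
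\begin{description}
\item[{\normalfont[K]}] There is a nonzero symmetric polynomial $p$ such that, for every Gr\"ossencharacter $\phi$, the two functions
\[
p(s-\alpha_1,\dots,s-\alpha_n)\,\Lambda(a,\phi,s),\qquad p(s-\alpha_1,\dots,s-\alpha_n)\,\Lambda(b,\hat\phi,k-s)
\]
continue to the same entire function of finite order.
\end{description}
For instance, [K] allows poles of bounded order at a fixed finite set of points for all $\phi$, together with arbitrary finite sets of poles for finitely many $\phi$. For $N\in\bZ_{>0}$, let $\Gamma_1^{(n)}(N)$ be the subgroup of $Sp(n,\bZ)$ defined by $C\equiv0$ and $\det D\equiv1\pmod N$.

\begin{thm}\label{thm:KM}
Assume that $(a,b)\neq(0,0)$ satisfies {\rm[K]}.

\noindent(i) $N\in\bQ$ and $2k\in\bZ$.

\noindent(ii) Let $k>n+1$. Then there are holomorphic Siegel modular forms $F_1^\sharp$ and $F_2^\sharp$ of weight $k$ for congruence subgroups such that $F_1^\sharp=(F_2^\sharp)^*$, and such that their Fourier coefficients at $T>0$ are $a(T)$ and $b(T)$. If $N\in\bZ$, then $F_1^\sharp$ is modular for $\Gamma_1^{(n)}(N)$, with a multiplier system when $k\notin\bZ$.
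\end{thm}

The proof is in \S\ref{sec:KM}. It also shows the converse, which is essentially Maass's theorem: the coefficients of such a pair $F_1^\sharp,F_2^\sharp$ satisfy [K].

\begin{rem}
Some condition on $k$ is needed in (ii). Let $c(T)$ be the coefficients of a cusp form of level one and weight $\frac{n+1}2+r$, with $r\in\bZ_{>0}$. By (\ref{eq:KM}), $a(T)=c(T)(\det T)^{-r}$ and a multiple $b$ of $a$ satisfy {\rm[K]} with $N=1$ and $k=\frac{n+1}2-r$. This weight can be negative. The same example explains the ideal $I$ in Theorem \ref{thm:main}.
\end{rem}

\subsection{Rankin--Selberg $L$-functions}

Let $n\geq3$, and let $\Pi=\bigotimes_v\Pi_v$ be an irreducible admissible representation of $GL(n,\bA)$. We assume that every $\Pi_v$ is generic, that the central character is trivial on $\bQ^\times$, and that the Euler product of $\Pi$ converges absolutely in a right half plane. For a cuspidal automorphic representation $\tau$ of $GL(m,\bA)$, let $\Lambda(s,\Pi\times\tau)$ be the product of the local $L$-factors over all places. Let $\nu=(\nu_1,\dots,\nu_m)$ be the infinitesimal character of $\tau_\infty$, and put $s+\nu=(s+\nu_1,\dots,s+\nu_m)$.
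\begin{description}
\item[{\normalfont[R]}] For each $1\leq m\leq n-1$ there is a nonzero symmetric polynomial $p_m$ with the following property. For every cuspidal $\tau$ on $GL(m,\bA)$ which is unramified at all primes, the two functions
\[
p_m(s+\nu)\,\Lambda(s,\Pi\times\tau),\qquad p_m(s+\nu)\,\varepsilon(s,\Pi\times\tau)\Lambda(1-s,\widetilde\Pi\times\tilde\tau)
\]
continue to the same entire function of finite order.
\end{description}

\begin{thm}\label{thm:GL}
If $\Pi$ satisfies {\rm[R]}, then there is an automorphic representation $\Pi'$ of $GL(n,\bA)$ such that $\Pi'_v\simeq\Pi_v$ for $v=\infty$ and for every prime $v$ at which $\Pi_v$ is unramified.
\end{thm}

This is proved in \S\ref{sec:GL}. The case $p_m=1$ is contained in \cite{BK2}. An isobaric sum $\sigma_1\boxplus\dots\boxplus\sigma_r$ of cuspidal representations satisfies [R]. Indeed, $\Lambda(s,\sigma_i\times\tau)$ has at most simple poles, and they occur only when $\tau|\det|^s$ is $\tilde\sigma_i$ or $\tilde\sigma_i|\det|$.

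\section{Preparation}

\subsection{Characteristic varieties}

Let $A$ and $I$ be as in \S\ref{subsec:main}. A finitely generated $A$-module $M$ has an associated variety $\mathrm V(M)$ in the nilpotent cone of $\g^*$, whose dimension is the Gelfand--Kirillov dimension of $M$. We use the following theorem of Losev \cite[Theorem 1.1 (1)]{Lo}. If $S$ is a simple module, and a nilpotent orbit meets $\mathrm V(S)$ in a non-empty open subset, then the closure of this orbit is $\mathrm V(A/\mathrm{Ann}\,S)$. Any orbit of maximal dimension meeting $\mathrm V(S)$ has this property.

Suppose that $M'\neq0$ is finitely generated and $IM'=M'$. A simple quotient $S$ of $M'$ satisfies $IS=S$, so it is faithful. Taking $M'=I$, we see that $\mathrm V(A)$ is the closure of one orbit $\cO$. For general $M'$ we see that $\mathrm V(M')$ meets $\cO$. For a vector $m$ in an $A$-module, we put
\[
\Ch(m)=\mathrm V(Am)\cap\cO .
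\]

\begin{lem}\label{lem:ch}
Let $m,m'$ be vectors in an $(A,\Gamma)$-module $M$.

\noindent(i) $\Ch(m+m')\subset\Ch(m)\cup\Ch(m')$, $\Ch(um)\subset\Ch(m)$ and $\Ch(\gamma m)=\gamma\Ch(m)$ for $u\in A$ and $\gamma\in\Gamma$.

\noindent(ii) $m\in M_\tor$ if and only if $\Ch(m)\neq\cO$.

\noindent(iii) If $\Ch(m)=\emptyset$, then $Im=0$.

\noindent(iv) If a finite-dimensional $\Gamma$-stable subspace of $M$ lies in $M_\tor$, then $\Ch(m)=\emptyset$ for each of its vectors $m$.
\end{lem}

\begin{proof}
Part (i) follows from the additivity of associated varieties in exact sequences. Since $A$ is a domain, $A/Au$ has smaller dimension than $A$ for $u\neq0$, and this gives (ii). For (iii), apply the preceding paragraph to $M'=Im$. In (iv), the union of the sets $\Ch(m)$ is a proper closed $\Gamma$-stable subset of $\cO$. By Zariski density it is $\bG$-stable, hence empty.
\end{proof}

\subsection{Arithmetic groups}

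We use the theorem of Oh \cite{Oh} and Benoist--Miquel \cite{BM} in the following form.

\begin{thm}\label{thm:Oh}
Let $n\geq2$. A discrete subgroup of $Sp(n,\bR)$ which contains lattices of $\ru(V)$ and of $\rub(V)$ is an arithmetic lattice.
\end{thm}

\begin{lem}\label{lem:weight}
Let $n\geq2$, let $\Gamma$ be a lattice in $Sp(n,\bR)$, and let $\widetilde\Gamma$ be its inverse image in $\widetilde G$. Suppose that a character of $\widetilde\Gamma$ takes the value $e(\mu)$ at $(1,2\pi\sI)$. Then $\mu\in\bQ$. If $\Gamma$ is commensurable with $Sp(n,\bZ)$, then $2\mu\in\bZ$.
\end{lem}

\begin{proof}
The group $\widetilde G$ has property (T), hence so does $\widetilde\Gamma$ \cite[\S1.7]{BHV}. Therefore the character has finite order. By Deligne \cite{De}, every subgroup of finite index in the inverse image of $Sp(n,\bZ)$ contains $(1,4\pi\sI)$.
\end{proof}

\subsection{Spectral inversion}\label{subsec:inv}

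We use two standard facts. First, let $h_1,h_2$ be smooth functions on $\bR_{>0}$. Suppose that the Mellin transforms of all $(t\,d/dt)^jh_1$ converge absolutely for $\mathrm{Re}(s)\gg0$, and those of all $(t\,d/dt)^jh_2$ for $\mathrm{Re}(s)\ll0$. If the Mellin transforms of $h_1$ and $h_2$ continue to the same entire function, of finite order in vertical strips, then $h_1=h_2$. This follows from the Phragm\'en--Lindel\"of principle and a shift of the contour.

Second, consider a continuous rapidly decreasing function on the quotient of $SL(m,\bR)$ by $SL(m,\bZ)$, or on its adelic counterpart. It vanishes if it is orthogonal to all cusp forms and to all Eisenstein series induced from cuspidal data in the domain of convergence. This is the density of pseudo-Eisenstein series \cite[II.1.12]{MW}.

\section{Invariance modulo torsion}\label{sec:torsion}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:main}. Put $d=\dim\cO$. For $-1\leq r\leq d-1$, let $M_r$ be the set of $m\in M$ with $\dim\Ch(m)\leq r$, where $\dim\emptyset=-1$. By Lemma \ref{lem:ch}, this is an $(A,\Gamma)$-submodule, $M_{d-1}=M_\tor$, and $IM_{-1}=0$. The group $\bG$ acts on $A$ locally finitely and algebraically. Hence $\Gamma$ and $\bG$ have the same stable subspaces in $A$.

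\subsection{Removing components of one dimension}

\begin{lem}\label{lem:step}
Assume that $\Gamma$ has {\rm(FW)}. Let $0\leq r\leq d-1$, and let $f\in M$ satisfy $\gamma f-f\in M_r$ for all $\gamma$. Then there are a nonzero finite-dimensional $\bG$-submodule $E\subset A$ and a $\Gamma$-equivariant linear map $\varphi\colon E\to M/M_{r-1}$ with $\varphi(e)\equiv ef \pmod{M_r}$.
\end{lem}

\begin{proof}
Let $\cW$ be the set of irreducible closed subvarieties of $\cO$ of dimension $r$. Every $\Gamma$-orbit in $\cW$ is infinite, since the union of a finite orbit would be a proper $\bG$-stable subset of $\cO$. For $W\in\cW$, the set
\[
M^W=\{m\in M\mid W\not\subset\Ch(m)\}
\]
is an $A$-submodule, because $W$ is irreducible. We have $\gamma M^W=M^{\gamma W}$. A vector of $M_r$ lies in $M^W$ for all but finitely many $W$. It lies in every $M^W$ if and only if it lies in $M_{r-1}$.

Let $\Omega$ be the set of pairs $(W,x)$, where $W\in\cW$ and $x$ belongs to the image of $f+M_r$ in $M/M^W$. Since $f+M_r$ is $\Gamma$-stable, $\Omega$ is a $\Gamma$-set. The subset
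\[
S=\{(W,\ f\bmod M^W)\mid W\in\cW\}
\]
differs from each of its translates by a finite set. By (FW), it differs by a finite set from a $\Gamma$-stable subset $S'$. The number of points of $S'$ over $W$ is constant on orbits, and it equals $1$ for all but finitely many $W$. As the orbits are infinite, it equals $1$ for all $W$. We thus obtain classes $x_W\in M/M^W$ with $\gamma x_W=x_{\gamma W}$. They are represented by $f$, except for finitely many $W_1,\dots,W_t$.

Choose $m_i\in M_r$ such that $f+m_i$ represents $x_{W_i}$. The vector $(m_1,\dots,m_t)$ of $M^t$ is torsion, so some nonzero $u\in A$ kills every $m_i$. Then $uf\equiv ux_W \pmod{M^W}$ for all $W$. Translating by $\gamma$, we get
\begin{equation}\label{eq:germ}
\gamma(uf)\equiv\gamma(u)\,x_W \pmod{M^W}\qquad(\gamma\in\Gamma,\ W\in\cW).
\end{equation}
Let $E$ be the span of the elements $\gamma(u)$, and put
\[
\varphi\Bigl(\sum c_\gamma\gamma(u)\Bigr)=\sum c_\gamma\,\gamma(uf)\bmod M_{r-1}.
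\]
To see that this is well defined, suppose that $\sum c_\gamma\gamma(u)=0$. Then $\sum c_\gamma\gamma(uf)=\sum c_\gamma\gamma(u)(\gamma f-f)$ lies in $M_r$. By (\ref{eq:germ}) it lies in every $M^W$, hence in $M_{r-1}$. The required properties of $\varphi$ are clear from the definition.
\end{proof}

\begin{prop}\label{prop:E}
Under the assumptions of Theorem \ref{thm:main}, there are a nonzero finite-dimensional $\bG$-submodule $E\subset A$ and a $\Gamma$-equivariant linear map $\varphi\colon E\to M$ with $\varphi(e)-ef\in M_\tor$.
\end{prop}

\begin{proof}
We prove by induction on $r$, for all $(A,\Gamma)$-modules at once, the statement with $M_r$ in place of $M_\tor$ in both the hypothesis and the conclusion. For $r=-1$, take any nonzero finite-dimensional $\bG$-submodule $E\subset I$ and put $\varphi(e)=ef$.

Let $r\geq0$. Take $E_1$ and $\varphi_1$ from Lemma \ref{lem:step}, and lift $\varphi_1$ to a linear map $f_1\colon E_1\to M$. The space $M'=\Hom_\bC(E_1,M)$ is an $(A,\Gamma)$-module, where $A$ acts on the values and $\Gamma$ acts by conjugation. We have $M'_{r-1}=\Hom_\bC(E_1,M_{r-1})$, so $\gamma f_1-f_1\in M'_{r-1}$. The induction hypothesis gives $E_2\subset A$ and an equivariant map $E_2\to M'$. We view it as an equivariant map $\varphi_2\colon E_2\otimes E_1\to M$, and then
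\[
\varphi_2(e_2\otimes e_1)\equiv e_2f_1(e_1)\equiv e_2e_1f\pmod{M_r}.
\]
The product $E=E_2E_1$ is nonzero, since $A$ is a domain. Compose $\varphi_2$ with a $\bG$-equivariant section of $E_2\otimes E_1\to E$.
\end{proof}

\subsection{Construction of automorphic forms}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\varphi_0\colon E\to M$ from Proposition \ref{prop:E}. The set $AE$ is a nonzero two-sided ideal, so it contains $I$. The equivariant map $u\otimes e\mapsto u\varphi_0(e)$ takes torsion values on the kernel of $A\otimes E\to AE$. By Lemma \ref{lem:ch} (iv), these values lie in $M_{-1}$. We obtain an $A$-linear equivariant map $\bar\varphi\colon I\to M/M_{-1}$ with $\bar\varphi(u)\equiv uf\pmod{M_\tor}$. Since $I$ kills $M_{-1}$, the formula $\varphi(u\otimes u')=u\bar\varphi(u')$ defines the required map.

The difference of two such maps is equivariant and has torsion values. By Lemma \ref{lem:ch} its values are killed by $I$. Hence it vanishes on $I\tilde I=\tilde I$.
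\end{proof}

We note that the proof of uniqueness uses only the Zariski density of $\Gamma$, and that $\varphi$ depends only on the class of $f$ in $M/M_\tor$.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $f\in M$ represent the invariant vector, and take $\varphi$ from Theorem \ref{thm:main}. It is nonzero because $f$ is not torsion. Make $V_K$ a right $A$-module by $v\cdot u=\check uv$, and put $V'=V_K\otimes_A\tilde I$. This is a Harish-Chandra module for the diagonal action, under which $Y\in\g$ acts as right multiplication by $-Y$. Define
\begin{equation}\label{eq:Phi}
\Phi(v\otimes x)(g)=\langle\varphi(gx),\,gv\rangle\qquad(g\in G_\bR).
\end{equation}
This is well defined by the $A$-linearity of $\varphi$. The functions $\Phi(v\otimes x)$ are left $\Gamma$-invariant and of moderate growth, and $\Phi$ intertwines the diagonal action with right translation. So $\Phi$ is a nonzero map from $V'$ to automorphic forms.

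Let $V''$ be the kernel of the map $V'\to V_K$ given by $v\otimes x\mapsto v\cdot\bar x$. For $u,u'\in I$ we have $(v\otimes x)uu'=v\cdot\bar x\otimes(u\otimes u')$. Hence $V''I=0$, whereas $V'I=V'$. It follows that $\Phi(V'')\neq\Phi(V')$. The quotient $\Phi(V')/\Phi(V'')$ is then a nonzero subquotient of the irreducible module $V_K$.
\end{proof}

\section{Automorphic pairs}\label{sec:pair}

In this section we prove Theorem \ref{thm:pair}. We let $\widetilde G$ act on the left by $gT=T|g^{-1}$. A finite union of sets $Z_\xi$ will be called \emph{thin}. Lattices are Zariski dense in $V$, so we have the following principle.
\begin{description}
\item[{\normalfont[P]}] A distribution on $V$ is zero if its support is stable under a lattice of translations and is contained in a thin set.
\end{description}

Put $S_\infty=T_1$ on $U_\infty$, and $S_0=e^{\pi\sI n\mu/2}\,T_2|\tilde w$ on $U_0$. Then (\ref{eq:pair}) says that $S_\infty=S_0$ on $U_\infty\cap U_0$. The sections $S_\infty$ and $S_0$ are eigenvectors for $\ru(L_1^\vee)$ and $\rub(L_2^\vee)$ respectively. We twist by the eigencharacters, and let the free product $L_1^\vee*L_2^\vee$ act so that its first factor fixes $S_\infty$ and its second factor fixes $S_0$. Fix bases of the two lattices. By induction on the word length $\ell(\gamma)$,
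\begin{equation}\label{eq:generic}
\gamma S_\infty=S_\infty\quad\text{outside a union of $O(\ell(\gamma)+1)$ sets $Z_\xi$.}
\end{equation}
A word which is trivial in $G$ acts by a scalar, and this scalar is $1$ by (\ref{eq:generic}) and [P]. Hence $\Gamma$ itself acts. Each element acts by a scalar multiple of any of its lifts to $\widetilde G$.

\subsection{Discreteness}

\begin{prop}\label{prop:discrete}
The group $\Gamma$ is discrete.
\end{prop}

\begin{proof}
We use iterated commutators in the manner of Zassenhaus and Ghys \cite{Gh}. The Lie algebra of the closure of $\Gamma$ is stable under the Zariski dense group $\Gamma$. So if $\Gamma$ is not discrete, it is dense, and we assume this. Fix a norm on the Lie algebra $\g_\bR$, and a metric on $X$ invariant under a maximal compact subgroup.

Choose a finite set of elements $s\in\Gamma$ with no common nonzero fixed vector in $\g_\bR$. We take them so close to $1$ that $|\log[g,s]|\leq|\log g|/8$ for $g$ near $1$. Repeated commutators with these elements give $g_j\in\Gamma\smallsetminus\{1\}$ with
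\[
|\log g_j|\leq8^{-j},\qquad\ell(g_j)=O(2^j).
\]
Choose also finitely many $s_i\in\Gamma$ such that the operators $\Ad(s_i)$ span $\mathrm{End}(\g_\bR)$.

Call a finite set $\cX\subset\g_\bR$ a \emph{$(\delta,\eta)$-frame} if it lies in the ball of radius $\delta$, and the convex hull of $\pm\cX$ contains the ball of radius $\eta$. The set $\cX_0=\{\Ad(s_i)\log g_j\}_i$ is a $(\delta_0,\eta_0)$-frame with $\delta_0\asymp\eta_0\asymp|\log g_j|$. The $r$-neighborhood of $Z_\xi$ has volume $O(r)$, uniformly in $\xi$. Let $C_0$ be a large constant. By (\ref{eq:generic}), for large $j$ there is a ball in $V$ of radius $C_0\delta_0$ on which $S_\infty$ is fixed by all elements of $\exp\cX_0$.

Let $\cX_{m+1}$ be the set of logarithms of commutators of elements of $\exp\cX_m$. We have $\log[e^Y,e^{Y'}]=[Y,Y']+O(\delta^3)$ for $|Y|,|Y'|\leq\delta$, and $[\g_\bR,\g_\bR]=\g_\bR$. Hence there are constants $C>1>c$ for which a small $(\delta,\eta)$-frame with $C\delta^3\leq c\eta^2$ yields a $(C\delta^2,c\eta^2)$-frame. For large $j$ we have $c\eta_0\geq(C\delta_0)^{5/4}$. This inequality persists, and $\cX_m$ is a $(\delta_m,\eta_m)$-frame with
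\[
C\delta_m=(C\delta_0)^{2^m},\qquad c\eta_m=(c\eta_0)^{2^m},\qquad\delta_m^2/\eta_m\to0 .
\]
Passing from $\cX_m$ to $\cX_{m+1}$ reduces the radius of the ball of invariance by $O(\delta_m)$. If $C_0$ is large enough, there is therefore a ball $B$ on which $S_\infty$ is fixed by $\exp\cX_m$ for every $m$.

Scalars cancel in commutators. So for $m\geq1$ and $Y\in\cX_m$, the element $\exp Y$ acts through the exponential map of $\widetilde G$. For a test function $f$ supported in $B$, Taylor's formula gives $\langle YS_\infty,f\rangle=O(\delta_m^2)$. By the frame property, $\langle YS_\infty,f\rangle=O(\delta_m^2/\eta_m)$ for every fixed $Y\in\g_\bR$. Hence $\g_\bR$ kills $S_\infty$ on $B$.

Finitely many $\Gamma$-translates of $B$ cover $X$. By (\ref{eq:generic}), $\g_\bR$ kills $S_\infty$ outside a thin set. By [P], all first derivatives of $T_1$ vanish, contrary to the assumption.
\end{proof}

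\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Part (i) follows from Proposition \ref{prop:discrete} and Theorem \ref{thm:Oh}. Let $\mathcal C=\Gamma\infty\cup\Gamma0$. This set is Zariski dense in $X$, and the stabilizers of its points are parabolic subgroups defined over $\bQ$.

The translates $\gamma S_\infty$ and $\gamma S_0$ are sections over sets $U_\eta$ with $\eta\in\mathcal C$, and any two of them agree outside a thin set. Two translates over the same $U_\eta$ are fixed by commensurable lattices in the unipotent radical at $\eta$, so they coincide by [P]. We thus have one section $S_\eta$ for each $\eta\in\mathcal C$, with $\gamma S_\eta=S_{\gamma\eta}$.

Let $\eta,\eta'\in\mathcal C$ be transversal. We claim that $S_\eta=S_{\eta'}$ on $U_\eta\cap U_{\eta'}$. Choose coordinates in which this intersection is $\{\det x\neq0\}$. The common stabilizer of $\eta$ and $\eta'$ is a Levi subgroup over $\bQ$. Its derived group is $SL(n,\bR)$, acting by $x\mapsto ax\,{}^ta$, and it meets $\Gamma$ in a Zariski dense subgroup by Borel's density theorem.

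The support of $S_\eta-S_{\eta'}$ is stable under this subgroup. If it is not empty, its Zariski closure contains an irreducible hypersurface $\det x=c$ with $c\neq0$. The support lies in a thin set, so $\det x-c$ divides a nonzero polynomial $\det(Cx+D)$. Comparing degrees, we find that $C$ is invertible and that
\[
\det(x+C^{-1}D)=\det x-c .
\]
Since $n\geq2$, the terms of degree $n-1$ give $C^{-1}D=0$. Then $c=0$, a contradiction. The claim follows.

For arbitrary $\eta,\eta'\in\mathcal C$ and $x\in U_\eta\cap U_{\eta'}$, choose $\xi\in\mathcal C$ transversal to $\eta$, $\eta'$ and $x$. Then $S_\eta=S_\xi=S_{\eta'}$ near $x$. The sets $U_\eta$ cover $X$, so the $S_\eta$ glue to a section $\lambda$ as in (ii). It is unique because the $\Gamma$-translates of $V$ cover $X$. Finally, $(1,2\pi\sI)$ acts by $e(\mu)$, and Lemma \ref{lem:weight} gives (iii). In the rational case, $\Gamma$ is commensurable with $Sp(n,\bZ)$ by Theorem \ref{thm:Oh}.
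\end{proof}

\section{Siegel modular forms}\label{sec:KM}

In this section we prove Theorem \ref{thm:KM}. The group $\widetilde G$ acts on $M=\Hol(\gH_n)$ in weight $k$, by $(h|(g,j))(Z)=e^{-kj(Z)}h(gZ)$ and $gh=h|g^{-1}$. Let $A$ be the image of $U(\mathfrak{sp}(n,\bC))$ in the Weyl algebra of differential operators with polynomial coefficients. It is a domain. Its central elements commute with translations and dilations, so they are scalars.

The algebra $\bD$ is a polynomial ring, and it is the image of the center of $U(\mathfrak{gl}(n))$. Replacing $Y$ by $Z$, we regard it as a subalgebra of $A$. It contains $\det Z\cdot\det(\partial/\partial Z)$, and it is stable under conjugation by $h\mapsto h^*$.

Call $h\in M$ \emph{special} if it is killed by a nonzero element of the Weyl algebra. The special functions form a module over the Weyl algebra, which is stable under $\widetilde G$ and contains $M_\tor$. In Lemmas \ref{lem:K}--\ref{lem:nonspecial}, the half-integral matrices may be replaced by any rational multiple of that lattice.

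\subsection{The differential equation}

\begin{lem}\label{lem:K}
The condition {\rm[K]} holds if and only if $D(F_1-F_2^*)=0$ for some nonzero $D\in\bD$.
\end{lem}

\begin{proof}
For $Y$ in a Siegel set with diagonal entries $y_j$, the function $F_i(\sI Y)$ and its derivatives are $O(\prod_jy_j^{-C}e^{-cy_j})$, because only $T>0$ occur. In particular, they decrease rapidly when $\det Y$ is fixed.

Let $D\in\bD$ be the operator whose adjoint has the eigenvalue $p(s-\alpha_1,\dots,s-\alpha_n)$ on $\phi\cdot\det^s$. We have $F_2^*(\sI Y/\sqrt N)=(\det Y)^{-k}F_2(\sI Y^{-1}/\sqrt N)$. Hence the two functions in [K] are the integrals of $DF_1$ and $DF_2^*$ against $\phi\cdot\det^s$. If [K] holds, then $DF_1=DF_2^*$ on $\sI\cP_n$ by \S\ref{subsec:inv}, and therefore on $\gH_n$. Conversely, if $DF_1=DF_2^*$, the integral converges for all $s$ and defines an entire function of finite order.
\end{proof}

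\begin{lem}\label{lem:special}
Let $h=\sum_{T\geq0}c(T)e(\tr TZ)$ be special, and suppose that the support of $c$ is stable under $SL(n,\bZ)$. Then $\det T$ takes only finitely many values on this support.
\end{lem}

\begin{proof}
The annihilator of $h$ in the Weyl algebra is stable under a lattice of translations, hence under all translations. Taking commutators with the partial derivatives, we find in it a nonzero operator with constant coefficients. So the support of $c$ is not Zariski dense. Its closure contains the hypersurface $\det=\det T$ whenever $c(T)\neq0$ and $\det T\neq0$.
\end{proof}

\begin{lem}\label{lem:nonspecial}
If {\rm[K]} holds and $F_1$ is special, then $a=b=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:K}, $F_2$ is also special. By Lemma \ref{lem:special}, the Dirichlet series (\ref{eq:KM}) for $a$ and for $b$ are finite sums. Let $\mathrm{Re}(s)\to+\infty$ along a generic horizontal line. The first function in [K] either vanishes identically or grows faster than every exponential. The second is bounded by an exponential. So both vanish for all $\phi$, and $DF_1=DF_2^*=0$.

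Now $DF_1=\sum a(T)P_T(Z)e(\tr TZ)$, with polynomials $P_T$ of bounded degree. No $P_T$ is zero, since otherwise the invariant operator $D$ would kill $e(\tr T'Z)$ for all $T'>0$. Such an expansion is unique, as one sees by taking differences along the period lattice. Hence $a=0$, and in the same way $b=0$.
\end{proof}

\subsection{The level and the weight}

From now on we assume [K] and $(a,b)\neq(0,0)$, so that $F_1$ is not special. Write $V_\bZ=Sym(n,\bZ)$. The function $F_1$ is fixed by $\ru(V_\bZ)$ and $\rmm(SL(n,\bZ))$, and $F_2^*$ is fixed by $\rub(NV_\bZ)$. By Lemma \ref{lem:K}, the class of $F_1$ in $M/M_\tor$ is fixed by the subgroup of $\widetilde G$ which these generate.

\begin{proof}[Proof of Theorem \ref{thm:KM} (i)]
Let $E_{ij}$ be the matrix units. The elements $x=\ru(E_{12}+E_{21})$ and $y=\rub(NE_{11})$ lie in a connected unipotent subgroup, and $[[x,y],x]=\ru(\pm2NE_{22})$. Hence
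\[
\sum_{T>0}a(T)\bigl(e(2Nt_{22})-1\bigr)e(\tr TZ)
\]
is special. If $N$ were irrational, this series would have the same support as $a$. By Lemma \ref{lem:special}, a nonzero polynomial in $\det(\partial/\partial Z)$ would then kill $F_1$. Thus $N\in\bQ$.

Let $N_1$ be the least positive integer in $N\bZ$. Let $\Gamma\subset Sp(n,\bZ)$ be generated by $\ru(V_\bZ)$, $\rmm(SL(n,\bZ))$ and $\rub(N_1V_\bZ)$. It has finite index, by Theorem \ref{thm:Oh}. A product of the lifted generators which is trivial in $G$ acts on $M$ by a scalar. This scalar is $1$, because $F_1\notin M_\tor$. So $\Gamma$ acts on $M$, each element acting by a scalar multiple of its lifts. Lemma \ref{lem:weight} gives $2k\in\bZ$.
\end{proof}

We have $\Gamma=\Gamma_1^{(n)}(N_1)$. By the congruence subgroup property \cite{BMS}, it suffices to check this in $Sp(n,\bZ_l)$ for each prime $l$. For $l\nmid N_1$ the generators give the whole group. For $l\mid N_1$, an element of $\Gamma_1^{(n)}(N_1)$ is a product of $\rub(N_1x)$, a Levi element whose determinant is congruent to $1$, and $\ru(x')$. The same decomposition of $\ru(tE_{11})\rub(N_1E_{11})$ supplies the determinant $1+N_1t$.

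\subsection{A vanishing lemma}

A holomorphic vector-valued modular form of highest weight $\kappa=(\kappa_1\geq\dots\geq\kappa_n)$ generates a module with infinitesimal character $(\kappa_j-j)_j$. The next lemma follows Weissauer \cite{We}. We give the proof because half-integral weights occur.

\begin{lem}\label{lem:vanish}
Let $k>n+1$. Suppose that $(\kappa_j-j)_j$ is a signed permutation of $(k-j)_j$, and that $\kappa\neq(k,\dots,k)$. Then there is no nonzero holomorphic modular form of weight $\kappa$ for $\Gamma$, with any multiplier system.
\end{lem}

\begin{proof}
Let $p$ and $q$ be the numbers of indices $j$ with $\kappa_j=\kappa_n$ and with $\kappa_j=\kappa_n+1$. Put $m=n-\kappa_n$. The last $p+q$ entries of $(\kappa_j-j)_j$ are
\[
-m,\ \dots,\ -m+p-1\qquad\text{and}\qquad-m+p+1,\ \dots,\ -m+p+q .
\]
No entry lies in $[-1,1]$, and $-m<0$ because $\kappa\neq(k,\dots,k)$. Hence all of these are less than $-1$, and
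\begin{equation}\label{eq:pq}
\kappa_n<n-p-q .
\end{equation}

Let $h$ be a form of weight $\kappa$. We show that it is square integrable. Consider a translate of $h$ by $Sp(n,\bZ)$ on a Siegel set, with diagonal coordinates $1\ll y_1\ll\dots\ll y_n$. By Koecher's principle only $T\geq0$ occur. Let $h_r$ be the sum of the terms for which $t_{rr}$ is the last nonzero diagonal entry, and let $h_0$ be the constant term.

By Zariski density, the values of $h_r$ are fixed by the group $\left(\begin{smallmatrix}1_r&*\\0&SL(n-r)\end{smallmatrix}\right)$. So $h_r=0$ unless $\kappa_{r+1}=\dots=\kappa_n$, that is, unless $n-r\leq p$. In that case $\kappa_n<r$ by (\ref{eq:pq}), and the square of the invariant norm of $h_r$ is
\[
O\bigl(e^{-cy_r}(y_{r+1}\cdots y_n)^{\kappa_n}\bigr),
\]
without the first factor if $r=0$. This is integrable for the invariant measure $\prod_jy_j^{-j}\,dy_j/y_j$.

If $h\neq0$, the irreducible lowest weight module of weight $\kappa$ is therefore unitary. By the classification of unitary lowest weight modules \cite{EHW}, this forces $\kappa_n\geq n-p-q/2$. That contradicts (\ref{eq:pq}).
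\end{proof}

\subsection{The modular form}

\begin{proof}[Proof of Theorem \ref{thm:KM} (ii)]
The group $\Gamma$ has property (T). Proposition \ref{prop:E} gives a nonzero finite-dimensional $E\subset A$ and an equivariant map $\varphi\colon E\to M$, such that $t(e)=\varphi(e)-eF_1$ is torsion. We must extract a scalar form from $\varphi$.

Let $Z_0=\sI\,1_n$, and let $\widetilde K$ be its stabilizer in $\widetilde G$. Let $\mathfrak M$ be the space of linear forms on $M$ which depend only on a finite jet at $Z_0$. This is the generalized Verma module with lowest $\widetilde K$-type $(k,\dots,k)$, generated by the evaluation $v_0$. It is irreducible, since $k>n+1$. The map $\pi\colon E\otimes\mathfrak M\to\mathfrak M$ given by $e\otimes v\mapsto v\circ e$ is a nonzero homomorphism, hence surjective. Define
\[
\Phi(e\otimes v)(g)=\langle v,\ g^{-1}\varphi(ge)\rangle\qquad(g\in\widetilde G).
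\]
Then $\Phi$ is a $(\g,\widetilde K)$-homomorphism into the functions on $\widetilde G$ which are left invariant under the lifted generators of $\Gamma$.

Let $\mathfrak N$ be the generalized eigenspace of $Z(\g)$ in $E\otimes\mathfrak M$ for the infinitesimal character of $\mathfrak M$. Then $\pi(\mathfrak N)=\mathfrak M$. Call $\sum\kappa_j$ the \emph{degree} of a $\widetilde K$-type $\kappa$. The degrees in $\mathfrak N$ are bounded below, and the antiholomorphic operators $\mathfrak p^-$ lower the degree. A $\widetilde K$-type of least degree in $\Phi(\mathfrak N)$ is killed by $\mathfrak p^-$, so it defines a holomorphic modular form. By Lemma \ref{lem:vanish}, no degree less than $nk$ occurs in $\Phi(\mathfrak N)$.

Choose $y=\sum e_i\otimes v_i\in\mathfrak N$ of type $(k,\dots,k)$ with $\pi(y)=v_0$. Then $\mathfrak p^-\Phi(y)=0$. Hence $\Phi(y)(g)=(F_1^\sharp|g)(Z_0)$ for a holomorphic modular form $F_1^\sharp$ of weight $k$ for $\Gamma$. If $\varphi(e)$ is replaced by $eF_1$, the same formula gives $(F_1|g)(Z_0)$. Therefore
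\[
\bigl((F_1^\sharp-F_1)|g\bigr)(Z_0)=\sum_i\langle v_i,\ g^{-1}t(ge_i)\rangle .
\]
Both sides extend holomorphically to $g$ near $1$ in $Sp(n,\bC)$. Take $g=\ru(Z-Z_0)$. Then $ge_i$ is a polynomial in $Z$ with values in $E$. So $F_1^\sharp-F_1$ is a combination of derivatives of the functions $t(e)$, with polynomial coefficients. In particular, it is special.

Define $F_2^\sharp$ by $(F_2^\sharp)^*=F_1^\sharp$. Both $F_i^\sharp$ are periodic and $SL(n,\bZ)$-invariant, and both differences $F_i^\sharp-F_i$ are special. Write $F_i^\sharp-F_i=h_i+h_i'$, where $h_i$ collects the terms with $T>0$ and $h_i'$ those with $\det T=0$. By Lemma \ref{lem:special}, $h_i$ involves only finitely many classes of $T$. We have
\[
h_1-h_2^*=-(F_1-F_2^*)-h_1'+(h_2')^* .
\]
The operator $\det Z\cdot\det(\partial/\partial Z)$ kills $h_1'$, and its conjugate under $*$ kills $(h_2')^*$. Since $\bD$ is a commutative domain, a nonzero element of $\bD$ kills $h_1-h_2^*$. By Lemmas \ref{lem:K} and \ref{lem:nonspecial}, $h_1=h_2=0$. This proves (ii).
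\end{proof}

The same two operators show that the nonsingular parts of any modular pair $F_1^\sharp=(F_2^\sharp)^*$ with $SL(n,\bZ)$-invariant coefficients satisfy [K].

\section{The converse theorem for $GL(n)$}\label{sec:GL}

In this section we prove Theorem \ref{thm:GL}. Let $V$ be the Casselman--Wallach completion of $\Pi_\infty$, and let $M$ be its continuous dual. Let $A$ be the quotient of $U(\mathfrak{sl}(n,\bC))$ by the central character of $M$. By Kostant's theorem, $\gr A$ is the ring of functions on the nilpotent cone $\cN$. In particular $A$ is a domain.

Let $N$ be the conductor of $\Pi$. Let $K_1(N)\subset GL(n,\hat\bZ)$ consist of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $N$, and put $\Gamma=GL(n,\bQ)\cap K_1(N)$. Fix the standard additive character $\psi$ of $\bA/\bQ$, and let $\xi_f$ be the new vector of $\bigotimes_{p}\Pi_p$. It is fixed by $K_1(N)$, and its Whittaker function does not vanish at $1$ \cite{JPSS1}, \cite{Mt}. We embed $H=GL(n-1)$ in the upper left corner of $GL(n)$.

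\subsection{The Whittaker sums}

Let $P$ be the standard parabolic subgroup of type $(n-1,1)$, and let $Q$ be its opposite. For $\xi=v\otimes\xi_f$, let $W_\xi$ be the Whittaker function, and let $\cU_\xi,\cV_\xi$ be the Whittaker sums of \cite[\S6]{CPS}. We recall their properties, which rest on the local theory in \cite{JPSS2} and \cite{Ja}.
\begin{enumerate}
\item[(a)] The series $\cU_\xi$ and $\cV_\xi$ converge absolutely, and are left invariant under $P(\bQ)$ and $Q(\bQ)$ respectively. The $\psi$-Whittaker coefficient of $\cU_\xi$ is $W_\xi$. Both decrease rapidly on $H(\bQ)\backslash H(\bA)$ when $|\det|$ is fixed.
\item[(b)] Let $\phi$ be a factorizable vector in an irreducible generic representation $\tau$ of $H(\bA)$, realized by cusp forms or Eisenstein series. The integrals of $\cU_\xi$ and $\cV_\xi$ against $\phi\,|\det|^{s-1/2}$ converge for $\mathrm{Re}(s)\gg0$ and $\mathrm{Re}(s)\ll0$ respectively. They equal
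\[
c(s)\Lambda(s,\Pi\times\tau)\qquad\text{and}\qquad c(s)\varepsilon(s,\Pi\times\tau)\Lambda(1-s,\widetilde\Pi\times\tilde\tau),
\]
with the same entire function $c(s)$, which is of finite order in vertical strips.
\end{enumerate}
Put $f_1(v)=\cU_{v\otimes\xi_f}(1)$ and $f_2(v)=\cV_{v\otimes\xi_f}(1)$. They belong to $M$ by the Banach--Steinhaus theorem.

We need one fact about $\cN$. Let $\chi\colon\cN\to\bC^{n-1}$ give the characteristic polynomial of the upper left block. Suppose that this block is $\diag(x_i)$, with distinct nonzero $x_i$. Then nilpotency determines the last diagonal entry, and it determines the products $y_iz_i\neq0$ of the entries in the last column and the last row. Hence $\chi$ is dominant, and its generic fiber is a single $H(\bC)$-orbit. By classical invariant theory, $\chi$ generates the ring of $H$-invariants. Passing to symbols, we conclude that $Z(\mathfrak{gl}(n-1))$ maps isomorphically onto $A^H$.

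\begin{lem}\label{lem:GLinv}
The class of $f_1$ in $M/M_\tor$ is $\Gamma$-invariant.
\end{lem}

\begin{proof}
Consider the nonzero symmetric polynomial
\[
p(x_1,\dots,x_{n-1})=\prod_{\emptyset\neq J\subset\{1,\dots,n-1\}}p_{|J|}\bigl((x_j)_{j\in J}\bigr).
\]
Choose $D\in Z(\mathfrak{gl}(n-1))$ such that replacing $v$ by $Dv$ multiplies the integrals in (b) by $p(s+\nu)$, where $\nu$ is the infinitesimal character of $\tau_\infty$.

The vector $\xi_f$ is fixed by $H(\hat\bZ)$, so only unramified $\tau$ contribute. Let $\tau$ be cuspidal, or be induced from cuspidal $\tau_1,\dots,\tau_r$ at a generic point of the domain of convergence. Its $L$- and $\varepsilon$-factors are the products of those of the $\tau_i$, and $p(s+\nu)$ is divisible by the product of the corresponding polynomials in [R]. So the integrals of $\cU_{D\xi}$ and $\cV_{D\xi}$ continue to the same entire function. By \S\ref{subsec:inv} and continuity in the inducing parameters, $\cU_{D\xi}=\cV_{D\xi}$ on $H(\bA)$. Hence $\check D(f_1-f_2)=0$, and $\check D\neq0$ in $A$.

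By (a), $f_1$ is fixed by $\Gamma\cap P$ and $f_2$ is fixed by $\Gamma\cap Q$. These two groups generate $\Gamma$. Indeed, they act on a last row $(Nc,d)$ by $c\mapsto ch$, by $d\mapsto d+Nc\cdot x$, and by $c\mapsto c+dy$, with $h\in H(\bZ)$ and $x,y\in\bZ^{n-1}$. Since $n\geq3$, we can pass to $c=(c_1,0,\dots)$ and then to the primitive vector $(c_1,d,0,\dots)$. After that we can reach $d=1$, and finally $c=0$.
\end{proof}

\begin{lem}\label{lem:GLnontor}
The vector $f_1$ is not torsion.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the annihilator of $f_1$ in $A$. It is stable under $\Gamma\cap P$. By Zariski density it is stable under $SL(n-1,\bC)$ and under the upper triangular unipotent group. Hence it kills all Fourier coefficients of $f_1$ along the latter group.

Fix a prime $l\nmid N$, and put $a_j=\diag(l^j,1,\dots,1)$. By (a), the functionals $v\mapsto W_v(a_j)W_{\xi_f}(a_j)$ are among these coefficients. We have $W_{\xi_f}(a_j)\neq0$ for infinitely many $j\geq0$, because $L(s,\Pi_l)$ is not a polynomial in $l^{-s}$.

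Let $\omega\in M$ be the Whittaker functional $v\mapsto W_v(1)$. The set of $h\in H(\bC)$ with $\Ad(h)\mathfrak a\cdot\omega=0$ is Zariski closed, and it contains infinitely many cosets of $SL(n-1,\bC)$. So it is all of $H(\bC)$. The $H$-stable left ideal $\mathfrak b=\sum_h\Ad(h)\mathfrak a$ therefore kills $\omega$ and all its $H(\bR)$-translates.

Suppose that $\mathfrak a\neq0$. The zero set of $\gr\mathfrak b$ is a proper closed $H$-stable subset of $\cN$, so it misses the generic fiber of $\chi$. Thus $\gr\mathfrak b$ contains a nonzero invariant. By complete reducibility, $\mathfrak b$ contains a nonzero element $D'$ of $A^H$. Then $W_{\check D'v}$ vanishes on $H(\bR)$ for every $v$. But $D'$ multiplies the local Rankin--Selberg integrals of $\Pi_\infty\times\tau_\infty$ by a nonzero polynomial in $s+\nu$. For a generic principal series $\tau_\infty$, all these integrals would vanish, contrary to \cite{Ja}.
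\end{proof}

\subsection{Hecke operators}

\begin{proof}[Proof of Theorem \ref{thm:GL}]
Let $\bar f$ be the class of $f_1$ in $M/M_\tor$. It is nonzero and $\Gamma$-invariant, and $\Gamma$ has property (T). Let $\varphi$ and $\Phi$ be as in Theorem \ref{thm:main} and (\ref{eq:Phi}). The image of $\Phi$ consists of automorphic forms on
\[
\Gamma\backslash GL(n,\bR)=GL(n,\bQ)\backslash GL(n,\bA)/K_1(N),
\]
and it has $\Pi_\infty$ as a quotient. We determine the action of the Hecke operators on it.

Let $l\nmid N$ be a prime. Write an integral double coset of $GL(n,\bZ_l)$ as a disjoint union of cosets $b\,GL(n,\bZ_l)$. We take $b$ integral and upper triangular, with powers of $l$ on the diagonal. Let $d_b$ be the last diagonal entry of $b$, and let $c$ be the eigenvalue of the double coset on $\Pi_l$. At the primes dividing $N$, the matrix $b$ acts on $\xi_f$ by $\theta(d_b)$, where $\theta$ is the Dirichlet character given by the central character. Since $b\in P(\bQ)$, property (a) gives
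\begin{equation}\label{eq:hecke}
\sum_b\theta(d_b)^{-1}\,b\bar f=c\bar f .
\end{equation}
For $d$ prime to $N$, choose $\sigma_d\in GL(n,\bZ)$ with last row congruent to $(0,\dots,0,d^{-1})$ modulo $N$. It normalizes $\Gamma$. The Hecke operator on $\Gamma$-invariant vectors is $\mathcal T=\sum_bb\,\sigma_{d_b}$.

We claim that $\bar f'=\sigma_l\bar f-\theta(l)^{-1}\bar f$ is zero. For the double coset of $\diag(l,1,\dots,1)$, the only representative with $d_b\neq1$ is $b_0=\diag(1,\dots,1,l)$. By (\ref{eq:hecke}), $\mathcal T\bar f-c\bar f=b_0\bar f'$. So $\bar f'$ is invariant under both $\Gamma$ and $b_0^{-1}\Gamma b_0$. The group $\Gamma'$ generated by these two is not discrete, since it contains a lattice in $SL(n,\bZ)$ and an element of non-integral trace $n+N/l$. Hence its closure contains $SL(n,\bR)$.

Suppose that $\bar f'\neq0$. The maps of Theorem \ref{thm:main} for $\Gamma$ and for $b_0^{-1}\Gamma b_0$ coincide, by uniqueness for the intersection of these groups. The automorphic forms (\ref{eq:Phi}) attached to $\bar f'$ are then invariant under $\Gamma'$, hence under $SL(n,\bR)$. They cannot have the generic representation $\Pi_\infty$ as a quotient. This proves the claim.

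Now (\ref{eq:hecke}) says that $\mathcal T\bar f=c\bar f$, for every double coset at every $l\nmid N$. Write $\mathcal T=\sum_i\gamma_i$. The map $x\mapsto\sum_i\gamma_i\varphi(\gamma_i^{-1}x)$ is $A$-linear and $\Gamma$-equivariant, and it is congruent to $c\,\bar xf_1$ modulo torsion. By uniqueness it equals $c\varphi$. Thus the image of $\Phi$ consists of Hecke eigenforms with the eigenvalues of $\Pi$ at all $l\nmid N$.

Choose a form in this image which has nonzero image in $\Pi_\infty$. It generates a $GL(n,\bA)$-module of finite length. One of its composition factors $\Pi'$ contains $\Pi_\infty$ in its $K_1(N)$-invariants, with these Hecke eigenvalues. Then $\Pi'_\infty\simeq\Pi_\infty$, and $\Pi'_l\simeq\Pi_l$ for all $l\nmid N$.
\end{proof}

\end{document}
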